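# Gonality growth without expansion, in every characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ellenberg, Hall and Kowalski proved that covers of a fixed complex curve have large gonality when their Schreier graphs expand. We prove a polynomial lower bound for gonality that needs no expansion, is uniform in the base curve and the ramification, and holds in every characteristic. It applies to indecomposable covers whose monodromy group has polynomially bounded order, under a condition on its Sylow $p$-subgroups in characteristic $p$. The only exceptions are pullbacks of Galois covers of genus at most one and their quotients. This proves the Cadoret–Tamagawa conjecture on the geometric gonality of abstract modular curves. We also construct tame hyperelliptic covers in characteristic $p$ whose Schreier graphs are expanders, answering a question of Ellenberg, Hall and Kowalski in the negative.

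## 1. Introduction

We work over an algebraically closed field $k$ of characteristic $p\ge0$. A *cover* is a finite separable morphism of smooth connected curves. Its *monodromy group* is the Galois group of its Galois closure. The cover is *indecomposable* if this group acts primitively on the sheets. Genus and gonality refer to smooth projective models. Over a number field, gonality and monodromy mean the geometric ones.

### Previous results

Fix a complex curve $U$ and generators of its fundamental group. Étale covers $U_i\to U$ of degrees $n_i\to\infty$ are *esperantist* if their Schreier graphs have spectral gap $\gg(\log 2n_i)^{-B}$ for some $B$. Ellenberg, Hall and Kowalski [EHK, Theorem 8] proved that then
$$\operatorname{gon}(U_i)\gg n_i/(\log 2n_i)^{2B}.$$
By Faltings and Frey [Fr], a curve of gonality greater than $2d$ over a number field has finitely many points of degree at most $d$. Together these give the main theorem of [EHK].

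That argument needs a spectral gap, its constants depend on $U$, and it is complex analytic. In [EHK, §6.4] the authors ask whether expansion forces gonality growth for tame covers in characteristic $p$. The best related results I know are the following.

* **Positive characteristic.** Gonality growth is known for classical modular curves (Poonen [Po]) and Drinfeld modular curves (Cornelissen–Kato–Kool [CKK]). For covers attached to the mod $\ell$ cohomology of a smooth proper family, Cadoret and Tamagawa proved that the genus grows [CT19], and Cadoret proved gonality growth for the full Galois covers [Ca]. Growth of the geometric gonality of the intermediate covers is conjectured in [CT16], which contains partial results.
* **Varying base, in characteristic zero.** Looper and Yap [LY] bound the torsion of abelian varieties over function fields in terms of gonality. Kadets and Neftin [KN] give gonality bounds that grow with the number of branch points.
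* **Genus in place of gonality.** The Guralnick–Thompson conjecture, completed by Frohardt and Magaard [FM], restricts the composition factors of complex covers of bounded genus. See [Gu] for characteristic $p$.

### New results

Call a finite group **$(p,b)$-small** if a Sylow $p$-subgroup has an abelian subgroup of index at most $b$ generated by at most $b$ elements. For $p=0$ this is no condition. The property passes to sections, that is, to quotients of subgroups. For a prime $\ell\ne p$, every subgroup of $\mathrm{GL}_m(\mathbb F_\ell)$ is $(p,m!)$-small, because its $p$-subgroups are monomial over $\overline{\mathbb F}_\ell$.

For an integer $A\ge1$ put
$$\varepsilon(A)=(8A+8)^{-(2A+2)}.$$

**Theorem A.** *There is $n_0=n_0(p,b,A)$ with the following property. Let $C\to X$ be an indecomposable cover of projective curves of degree $n\ge n_0$. Suppose that its monodromy group $G$ is $(p,b)$-small and that $|G|\le n^A$. Let $H$ be a point stabilizer. Then one of the following holds.*

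1. *$\operatorname{gon}(C)>n^{\varepsilon(A)}$.*
2. *$G$ acts faithfully on a curve $Y$ of genus at most $1$, and $C\to X$ is the normalized pullback of $Y/H\to Y/G$ along a map $X\to Y/G$ of degree at most $\operatorname{gon}(C)$.*

Nothing is assumed about $X$ or the branch locus, and wild ramification is allowed. Case 2 is a true exception, since such a pullback has gonality at most $2\deg(X\to Y/G)$. In that case $G$ has an abelian subgroup of bounded index.

The first corollary gives the conclusion of the main theorem of [EHK] with no expansion hypothesis and no fixed base.

**Corollary B.** *For $b\ge5$ there are $c=c(p,b)>0$ and $\eta=\eta(b)>0$ with the following property. Let $C\to X$ be any cover whose monodromy group $G$ is $(p,b)$-small and has no section isomorphic to $\mathrm{Alt}_b$. Then*
$$\operatorname{gon}(C)\ge c\,|T|^{\eta}$$
*for every nonabelian simple section $T$ of $G$. If $C$ is defined over a number field, it has only finitely many points of degree less than $\frac c2|T|^\eta$.*

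For $G\le \mathrm{GL}_m(\mathbb F_\ell)$, let $G^+$ be the subgroup generated by the elements of order $\ell$. All the arithmetic applications in [EHK] use covers of the following kind.

**Corollary C.** *Let $\ell\ge\ell_0(p,m)$ be prime. Let $G\le\mathrm{GL}_m(\mathbb F_\ell)$ act faithfully on a curve $Y$, and suppose that $G^+$ is perfect. Then $\operatorname{gon}(Y/H)>\ell^{\varepsilon(m^2)}$ for every subgroup $H\le G$ not containing $G^+$.*

**Corollary D.** *Let $\mathcal X\to U$ be a smooth proper morphism to a smooth connected curve over $k$. Let $G_\ell$ be the image of $\pi_1(U)$ acting on $H^i(\mathcal X_{\bar u},\mathbb F_\ell)$, where $\bar u$ is a geometric point. There is $\varepsilon>0$ such that, for all large $\ell$, the cover of $U$ attached to any subgroup $H\le G_\ell$ not containing $G_\ell^+$ has gonality greater than $\ell^\varepsilon$. The covers attached to the other subgroups have bounded degree.*

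So along any sequence of these covers, the gonality tends to infinity if and only if the degree does. This proves the geometric-gonality conjecture of [CT16] for the abstract modular curves $C_0(\ell)$ and $C_1(\ell)$, with a polynomial rate.

In [EHK, Theorem 4] the required size of $\ell$ depends on the family. Once the monodromy is full, that dependence can be removed.

**Corollary E.** *Let $\mathcal A\to U$ be a principally polarized abelian scheme of relative dimension $g$ over any geometrically connected curve over any number field. Suppose that its geometric mod $\ell$ monodromy group is $\mathrm{Sp}_{2g}(\mathbb F_\ell)$, where $\ell\ge\ell_1(g)$. Then the mod $\ell$ Galois image of $\mathcal A_t$ contains $\mathrm{Sp}_{2g}(\mathbb F_\ell)$ for all but finitely many points $t$ of degree at most $\frac12\ell^{\varepsilon(4g^2)}$.*

Neither hypothesis on $G$ in Theorem A can be dropped. General rational functions, which have symmetric monodromy, show this for the bound on $|G|$. The next theorem shows it for smallness, and answers the question in [EHK, §6.4].

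**Theorem F.** *Let $k=\overline{\mathbb F}_p$, let $\lambda\in k\setminus\{0,1\}$, and let $U=\mathbb P^1\setminus\{0,1,\infty,\lambda\}$. For a large power $q$ of $p$ and $\alpha\in\mathbb F_q\setminus\{0,1,\lambda\}$, let $C_{q,\alpha}$ be the smooth projective model of*
$$\frac{\lambda\,t^{q+1}}{\alpha\,x}+\frac{(\lambda-1)(t-1)^{q+1}}{(1-\alpha)(x-1)}=1 .$$
*Then $x:C_{q,\alpha}\to\mathbb P^1$ is a tame cover of degree $q+1$, étale over $U$, with monodromy group $\mathrm{PGL}_2(\mathbb F_q)$. The curve $C_{q,\alpha}$ has genus $q$ and gonality $2$. Let $S$ denote a finite symmetric set of topological generators of $\pi_1^{\rm tame}(U)$.*

*(a) For every $S$ one can choose $\alpha=\alpha(q)$ so that the Schreier graphs form an expander family.*

*(b) Fix $\alpha,\lambda\in\mathbb F_{q_0}$ and let $q=q_0^j$, so that all the covers are defined over $\mathbb F_{q_0}$. The Schreier graphs are esperantist for every $S$, and are expanders for some $S$.*

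Part (a) uses a recent preprint of Becker and Breuillard [BB]. Nothing else depends on it.

For esperantist covers of a fixed complex curve, the bound of [EHK] remains numerically stronger than ours. It also applies to large alternating monodromy groups, which ours does not.

### Method

The conjugates of a function of small degree embed a curve in affine space. Conjugates of a gonal function were used before, for example in [Po] and [Ca]. In the spirit of Castelnuovo–Halphen theory, we show that the low-degree equations of this curve cut out a variety $V$ on which $G$ acts birationally.

The curves obtained by slicing $V$ have too many automorphisms for their genus, unless that genus is at most one. If $\dim V=1$, this gives case 2. If $\dim V\ge2$, we get a surface with many fibrations of genus at most one, and the classification of surfaces gives a contradiction. The proof of Theorem A uses neither growth theorems in groups nor the classification of finite simple groups.

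In §§2–5, "small" means $(p,b)$-small. The word "bounded" and implied constants refer to bounds depending only on $p,b,A$.

## 2. Small groups acting on curves and surfaces

All fields in this section have characteristic $p$. When $p=0$, "prime to $p$" is no condition.

**Lemma 2.1.** *Let $\Gamma$ be a small group and $K$ a field.*

1. *If $\Gamma\le\mathrm{GL}_m(K)$ with $m$ bounded, then $\Gamma$ has a normal abelian subgroup of bounded index and order prime to $p$.*
2. *If $\Gamma\le\mathrm{PGL}_2(K)$, then $\Gamma$ has a characteristic cyclic subgroup of bounded index and order prime to $p$.*
3. *If $\Gamma$ acts faithfully on a curve of genus at most $1$ over an algebraically closed field, then it has a normal abelian subgroup of bounded index with at most two generators.*

*Proof.* For $p>0$, the $p$-elements of $\mathrm{GL}_m(K)$ have order less than $pm$. Smallness therefore bounds the order of a Sylow $p$-subgroup of $\Gamma$. Brauer and Feit [BF] give a normal abelian subgroup whose index is bounded in terms of $p$, $m$ and that order. Its prime-to-$p$ part proves (1). For $p=0$ use Jordan's theorem.

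For (2), embed $\mathrm{PGL}_2$ in $\mathrm{GL}_3$. An abelian subgroup of $\mathrm{PGL}_2(K)$ of order prime to $p$ is cyclic or has order $4$. So $\Gamma$ has a normal cyclic subgroup of order prime to $p$ and bounded index $M$. Take the subgroup generated by all $M$-th powers in $\Gamma$.

Part (3) follows from (2) in genus $0$. In genus $1$, the translations in $\Gamma$ have index at most $24$. ∎

**Lemma 2.2.** *Let $L/K$ be a function field in one variable of genus $g\ge2$, and assume that it is a regular extension. Every small group $\Gamma\le\operatorname{Aut}(L/K)$ satisfies $|\Gamma|\ll g-1$.*

*Proof.* For $p=0$ this is Hurwitz's bound, so let $p>0$.

*The case where $K$ is algebraically closed.* Let $g_0$ be the genus of $L^\Gamma$. By Riemann–Hurwitz,
$$\chi:=\frac{2g-2}{|\Gamma|}=2g_0-2+\sum_x\Bigl(1-\frac1{e_x}+w_x\Bigr),\qquad w_x=\frac1{e_x}\sum_{i\ge1}(|I_i|-1).$$
Here $x$ runs over the branch points, the $I_i$ are the lower ramification groups at a point above $x$, and $e_x=|I_0|$. We must bound $\chi$ below, so assume $\chi\le1$. Then there are at most six branch points, and each $w_x\le3$.

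We claim that each $w_x$ has bounded denominator. Put $P=I_1$ and $t=[I_0:P]$. Call $i\ge1$ a *jump* if $I_i\ne I_{i+1}$. For a jump $i$, the group $I_i/I_{i+1}$ embeds in $(K,+)$, so it has bounded order by smallness. Its image is stable under multiplication by the $i$-th powers of the $t$-th roots of unity [Se, IV §2]. Hence $t\mid N_1i$ for some constant $N_1$.

The sum $\sum_{i\ge1}(|I_i|-1)$ is a sum of jumps, one for each nonidentity element of $P$. Therefore $N_1|P|w_x\in\mathbb Z$, and it remains to bound $|P|$.

Let $P'\le P$ be abelian, of index at most $b$, with at most $b$ generators. We may assume it is nontrivial, of exponent $p^j$. Its first upper jump equals its first lower jump, which is at least $t/N_1$. In a totally ramified cyclic $p$-extension of $K((z))$, each upper jump is at least $p$ times the preceding one (Schmid; see [OP, §3]). Apply this to a cyclic quotient of $P'$ of order $p^j$. The last upper jump $\upsilon$ of $P'$ then satisfies $\upsilon\ge p^{j-1}t/N_1$.

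Herbrand's formula gives $\sum_{i\ge1}(|P'\cap I_i|-1)\ge\frac12|P'|\upsilon$. Thus
$$3\ge w_x\ge \frac{p^{j-1}}{2bN_1}.$$
This bounds $p^j$, hence $|P|$, and proves the claim.

So $\chi=h-\sum_x1/e_x$, with at most six terms and with $h$ in a fixed finite set. Positive numbers of this form cannot tend to $0$. Indeed, along a subsequence $h$ and the number of terms are constant and each $e_x$ is nondecreasing, so $\chi$ is nondecreasing.

*The general case.* Over $\overline K$, the regular projective model of $L$ becomes an integral curve of arithmetic genus $g$. The group $\Gamma$ acts faithfully on its normalization, which has genus $\tilde g\le g$. If $\tilde g\ge2$, apply the first case.

If $\tilde g=1$, the preimage of the singular locus is a nonempty $\Gamma$-stable set of at most $2(g-1)$ points. Point stabilizers have order at most $24$, so $|\Gamma|\le48(g-1)$.

If $\tilde g=0$, Lemma 2.1(2) gives a subgroup $\Gamma'$ of bounded index and order prime to $p$. Then $L/L^{\Gamma'}$ is tame. Let $g'$ be the genus of $L^{\Gamma'}$. The Hurwitz formula over $K$ [Liu, Theorem 7.4.16] gives
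$$\frac{2g-2}{|\Gamma'|}=2g'-2+\sum_x\deg(x)\Bigl(1-\frac1{e_x}\Bigr).$$
A positive number of this form is at least $1/42$. ∎

Let $E$ be the function field of a surface over an algebraically closed field $\kappa$. A *fibration* is a subfield $E_0\supset\kappa$ of transcendence degree one that is algebraically closed in $E$. The extension $E/E_0$ is then regular (MacLane; see [Ba, Chapter 7]). Its genus is the *genus of the fibration*.

**Lemma 2.3.** *Let $J\le\operatorname{Aut}(E/\kappa)$ be small, and let $E_0$ be a fibration of genus at most $1$. Then either $E_0$ has a bounded number of $J$-conjugates, or $J$ has a subgroup $J'$ of bounded index such that $[J',J']$ lies in a cyclic central subgroup of $J'$.*

*Proof.* We may assume that $E_0$ has at least two conjugates. Choose a smooth projective model $\Sigma$ of $E$ on which $J$ acts regularly and all the conjugate fibrations are morphisms. Let $Z,Z'$ be general fibers of two different conjugates. They are integral curves of arithmetic genus at most $1$, and
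$$Z^2=Z'^2=0,\qquad Z\cdot Z'>0,\qquad K_\Sigma\cdot Z\le0,\qquad K_\Sigma\cdot Z'\le0 .$$

The equivariant minimal model program for surfaces holds in every characteristic (see [Is] and [KM, Example 2.18]). It gives a $J$-equivariant birational morphism $\rho:\Sigma\to\Sigma'$ to a smooth surface of one of three types.

*Type 1: $K_{\Sigma'}$ is nef.* Write $K_\Sigma=\rho^*K_{\Sigma'}+\sum m_iD_i$, where the $D_i$ are all the exceptional curves and $m_i>0$. Since $Z$ and $Z'$ are nef, they are orthogonal to $\rho^*K_{\Sigma'}$ and to every $D_i$. In particular their classes lie in $\rho^*\operatorname{Num}(\Sigma')$.

As $(Z+Z')^2>0$, the Hodge index theorem gives $K_{\Sigma'}\equiv0$. So $\operatorname{Num}(\Sigma')$ has rank at most $22$ [BM]. By Minkowski's theorem, a subgroup of bounded index in $J$ acts trivially on it. An element $j$ of this subgroup satisfies $Z\cdot jZ=0$, so it preserves the fibration. The first alternative holds.

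*Type 2: $\Sigma'$ is a del Pezzo surface.* Then $J$ acts faithfully on $H^0(-3K_{\Sigma'})$, which has dimension at most $55$. Apply Lemma 2.1(1).

*Type 3: $\Sigma'$ is an equivariant conic bundle over a curve $W$.* One of $Z,Z'$ dominates $W$, so $W$ has genus at most $1$. The kernel $J_1$ of the action on $W$ lies in $\mathrm{PGL}_2(\kappa(W))$, by Tsen's theorem. Let $N\le J_1$ be given by Lemma 2.1(2). It is normal in $J$.

For a generator of $N$, the invariant $\mathrm{tr}^2/\det$ equals $2+\zeta+\zeta^{-1}$, with $\zeta$ a primitive $|N|$-th root of unity. It lies in $\kappa$, so conjugation by $J$ preserves it. Hence $J$ acts on $N$ by $\pm1$.

By Lemma 2.1(3), some subgroup $J''$ of bounded index contains $N$, centralizes $N$, and acts on $W$ through an abelian group with at most two generators. Then $J''/N$ has boundedly many generators and a commutator subgroup of bounded order. Each generator therefore has a centralizer of bounded index, so the center of $J''/N$ has bounded index. Take $J'$ to be its preimage. ∎

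## 3. Interpolation

The first lemma is a form of the interpolation theorem of Chardin and Philippon [CP]. We include a proof because we need imperfect fields.

**Lemma 3.1.** *Let $K$ be an infinite field and $a\ge 1$ an integer. Let $z_1,\dots,z_t$ be distinct closed points of $\mathbb A^s_K$ that are isolated in the zero set of a family of polynomials of degree at most $a$. Then the polynomials of degree at most $sa$ surject onto $\prod_iK(z_i)$.*

*Proof.* Choose $s$ linear combinations of the given polynomials for which the $z_i$ remain isolated zeros. Homogenize them to degree $a$. Their zero scheme in $\mathbb P^s$ is a disjoint union $Z_0\sqcup Z_1$ of closed subschemes, with $Z_0$ supported on the $z_i$.

Let $\mathcal K$ be their Koszul complex twisted by $\mathcal O(sa)$, placed in degrees $-s,\dots,0$. Its terms are sums of sheaves $\mathcal O(ja)$ with $j\ge0$, which have no higher cohomology. So $H^0(\mathcal O(sa))$ surjects onto the hypercohomology $\mathbb H^0(\mathbb P^s,\mathcal K)$.

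The complex is exact outside $Z_0\cup Z_1$. By Mayer–Vietoris,
$$\mathbb H^0(\mathbb P^s,\mathcal K)=\mathbb H^0(\mathbb P^s\setminus Z_1,\mathcal K)\oplus\mathbb H^0(\mathbb P^s\setminus Z_0,\mathcal K).$$
On $\mathbb P^s\setminus Z_1$ the complex resolves $\mathcal O_{Z_0}(sa)$. So the first summand is $H^0(\mathcal O_{Z_0}(sa))$, which surjects onto $\prod_iK(z_i)$. ∎

**Lemma 3.2.** *Let $V\ne V'$ be irreducible components, both of dimension $r\ge1$, of the zero set in $\mathbb A^s_k$ of polynomials of degree at most $a$. Then some polynomial of degree at most $D=4rsa$ vanishes on exactly one of them.*

*Proof.* Assume $\deg V\le\deg V'$. For a closed set $W$, let $h_W$ be the dimension of the space of functions on $W$ given by polynomials of degree at most $D$. Chardin's bound [Ch] states that
$$h_V\le\deg V\binom{D+r}r .$$

General linear forms $y_1,\dots,y_r$ give finite maps from $V$ and $V'$ to $\mathbb A^r$, of degrees $\deg V$ and $\deg V'$. Apply Lemma 3.1 to the generic fiber, over $K=k(y_1,\dots,y_r)$. It gives $\deg V+\deg V'$ monomials of degree at most $sa$ that are $K$-linearly independent in $k(V)\times k(V')$. Multiplying them by monomials in the $y_i$ gives
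$$h_{V\cup V'}\ge2\deg V\binom{D-sa+r}r\ge2\Bigl(1-\frac1{4r}\Bigr)^r\deg V\binom{D+r}r>h_V .$$
So some polynomial of degree at most $D$ vanishes on $V$ but not on $V'$. ∎

**Lemma 3.3.** *Let $L/K$ be a function field in one variable of genus $g$, whose field of constants has degree $c$ over $K$. Let $z\in L$ be transcendental over $K$. Suppose that $L$ is spanned over $K(z)$ by the monomials of degree at most $m$ in $f_1,\dots,f_s$. Suppose also that each $f_i$ is algebraic over $K$ or satisfies $[L:K(f_i)]\le\Delta$. Then $c(g-1)\le ms\Delta$.*

*Proof.* Take all degrees and dimensions over $K$. Put $N=[L:K(z)]$ and $M=m\sum_i(f_i)_\infty$, so that $\deg M\le ms\Delta$. Multiply a monomial basis of $L/K(z)$ by $1,z,\dots,z^j$. This gives $(j+1)N$ independent elements of the Riemann–Roch space of $M+j(z)_\infty$. For large $j$, that space has dimension $\deg M+jN+c(1-g)$. ∎

## 4. Two lemmas on permutation groups

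**Lemma 4.1.** *Let $G$ be primitive on a set $\Omega$ of size $n$. Suppose that $G$ preserves a loopless matroid of rank $r\ge2$ on $\Omega$. Then every flat of rank $r-1$ has at most $4n^{1-2^{2-r}}$ elements.*

*Proof.* Let $\tau_in$ be the largest size of a flat of rank $i$. The flats of rank one form an invariant partition with more than one part. So they are singletons, and $\tau_1=1/n$.

We show that $\tau_i\le2\sqrt{\tau_{i-1}}$ for $2\le i\le r-1$. Induction then gives $\tau_i\le4n^{-2^{1-i}}$, as required.

Suppose instead that $\tau_{i-1}<\tau^2/4$, where $\tau=\tau_i$. Let $\mathcal F$ be the family of flats of rank $i$ and size $\tau n$. Two members meet in fewer than $\tau^2n/4$ points.

If $\mathcal F$ contained $M=\lceil2/\tau\rceil$ members, their union would have at least $(M\tau-(M\tau)^2/8)n$ points. This exceeds $n$, because $2\le M\tau\le3$. Hence $|\mathcal F|<2/\tau$.

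It follows that fewer than $n/2$ points lie in two or more members of $\mathcal F$. The set of such points is $G$-invariant, so it is empty. The members of $\mathcal F$ are therefore blocks. Their size lies strictly between $1$ and $n$, which contradicts primitivity. ∎

**Lemma 4.2.** *Let a finite group $J$ act transitively on a set $O$. Suppose that $[J,J]$ lies in a cyclic central subgroup $N$. Then every orbit of $J$ on $O\times O$ has size at most $|O|^{3/2}$.*

*Proof.* Let $H$ be the stabilizer of $u\in O$. The subgroup $HN$ is normal; let $t$ be its index. For $g\in J$, the stabilizer of $gu$ in $H$ is the kernel of the homomorphism
$$H\to N/(N\cap H),\qquad h\mapsto[h,g]=h^{-1}g^{-1}hg.$$
The target is cyclic of order $|O|/t$. The image is killed by $t$, since $[h,g]^t=[h,g^t]$ and $g^t\in HN$. So the $H$-orbit of $gu$ has size at most $\min(t,|O|/t)\le|O|^{1/2}$. ∎

## 5. Proof of Theorem A

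Put $R=2A+2$, so that $\varepsilon=\varepsilon(A)=(4R)^{-R}$. Throughout, $n$ is large in terms of $p,b,A$. Suppose that $f\in k(C)$ has degree $d=\operatorname{gon}(C)\le n^\varepsilon$.

Since $d<n$, we have $f\notin k(X)$. By indecomposability, the stabilizer of $f$ in $G$ is exactly $H$. So the set $\Omega$ of conjugates of $f$ is a faithful primitive $G$-set of size $n$.

Let $Y$ be the projective curve with function field $k(\Omega)$. Then $G$ acts faithfully on $Y$. All elements of $\Omega$ have the same degree $e$ on $Y$, and
$$e\le d|H|\le n^{\varepsilon-1}|G|\le n^A. \tag{1}$$

Since $f\in k(Y)^H$, we have $k(C)=k(X)\,k(Y)^H$ and
$$[k(X):k(Y)^G]=[k(C):k(Y)^H]\le d.$$
**It therefore suffices to prove that $Y$ has genus at most one.**

### Step 1. Coordinates

Choose $f_1,\dots,f_s\in\Omega$, with $s$ maximal, such that the $2^s$ multilinear monomials in the $f_i$ are linearly independent over $k$. Polynomials in the $f_i$ of degree at most $m$ in each variable have poles bounded by $m\sum_i(f_i)_\infty$. They therefore span a space of dimension at most
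$$sme+1. \tag{2}$$
Thus $2^s\le se+1$, and $s\ll\log n$.

By maximality, each $\omega\in\Omega$ can be written as
$$\omega=\frac{P_\omega(f_1,\dots,f_s)}{Q_\omega(f_1,\dots,f_s)},$$
with $P_\omega,Q_\omega\in k[T_1,\dots,T_s]$ multilinear and the denominator nonzero. Put $\rho_\omega=P_\omega/Q_\omega$, choosing $\rho_{f_i}=T_i$. The closure $Y^\circ\subset\mathbb A^s$ of the image of $(f_1,\dots,f_s)$ is birational to $Y$.

### Step 2. The variety cut out by equations of low degree

Let $Z_m$ be the zero set of all polynomials of degree at most $m$ that vanish on $Y^\circ$. Let $r(m)\ge1$ be the largest dimension of an irreducible component of $Z_m$ containing $Y^\circ$. This is a nonincreasing function of $m$.

We claim that $r(m)<R$ for $m\ge\sqrt n$. Otherwise, some $R$ coordinates are algebraically independent on a component of $Z_m$. No nonzero polynomial of degree at most $m$ in those coordinates then vanishes on $Y^\circ$. By (2), $m^R/R!\le sme+1$. This contradicts (1), because $m^{R-1}\ge n^{A+1/2}$.

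For $0\le j\le R-1$, put
$$\theta_j=(2R)^j\varepsilon\le2^{-R},\qquad m_j=\lfloor n^{1-\theta_j}\rfloor .$$
The $R$ numbers $r(m_j)$ are monotone and lie in $\{1,\dots,R-1\}$. So $r(m_j)=r(m_{j+1})$ for some $j$. Call this common value $r$, and set
$$\theta=\theta_j,\qquad a'=m_j,\qquad a=m_{j+1},\qquad\Lambda=n^{R\theta}.$$
Then
$$a\le n/\Lambda^2,\qquad n^\varepsilon\le\Lambda\le n^{2^{-R}}. \tag{3}$$
Each of $a$, $a'/a$ and $\Lambda$ is at least $n^\varepsilon$. So each exceeds any fixed power of $s$, and any fixed constant, once $n$ is large.

Let $V$ be an $r$-dimensional component of $Z_{a'}$ containing $Y^\circ$. Since $r(a)=r$, it is also a component of $Z_a$. By construction:

$(*)$ *A polynomial of degree at most $a'$ vanishes on $V$ if and only if it vanishes on $Y^\circ$.*

Put $F=k(V)$. The $\rho_\omega$ are regular at the generic point of $Y^\circ$, where they restrict to distinct nonconstant functions. So they define distinct nonconstant elements of $F$, and these generate $F$.

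### Step 3. The group $G$ acts on $F$

For $g\in G$, consider the rational self-map $\varphi_g=(\rho_{gf_1},\dots,\rho_{gf_s})$ of $\mathbb A^s$. It is defined at the generic point of $Y^\circ$, and it induces $g$ on $k(Y)$.

The function $\varphi_g^*\rho_\omega-\rho_{g\omega}$ vanishes on $Y^\circ$. It can be written with a numerator of degree at most $s^2+s$ and a denominator that is not identically zero on $Y^\circ$. By $(*)$,
$$\varphi_g^*\rho_\omega=\rho_{g\omega}\quad\text{on }V. \tag{4}$$

Let $V_g\supset Y^\circ$ be the closure of $\varphi_g(V)$. Taking $\omega=g^{-1}f_i$ in (4) shows that $V\dashrightarrow V_g$ is birational. So $\dim V_g=r$.

Let $D=4rsa$, and let $P$ be a polynomial of degree at most $D$ vanishing on $Y^\circ$. The polynomial
$$\Bigl(\prod_iQ_{gf_i}\Bigr)^D\varphi_g^*P$$
has degree at most $s^2D\le a'$ and vanishes on $Y^\circ$. It therefore vanishes on $V$. Hence $V_g\subset Z_D\subset Z_a$, and since $r(a)=r$, the variety $V_g$ is a component of $Z_a$.

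The inclusions $Y^\circ\subset V_g\subset Z_D$ and $(*)$ show that the same polynomials of degree at most $D$ vanish on $V_g$, on $Y^\circ$ and on $V$. By Lemma 3.2, $V_g=V$.

Thus (4) defines a faithful action of $G$ on $F$. From now on we identify $\omega$ with $\rho_\omega$, and regard $\Omega$ as a $G$-stable subset of $F$.

### Step 4. Degrees

**Claim.** *Let $B\subset\Omega$ be a transcendence basis of $F/k$. Then $F$ is spanned over $k(B)$ by the monomials of degree at most $sa$ in $f_1,\dots,f_s$, and*
$$[F:k(B)]\le\Lambda|G|/n^r. \tag{5}$$

The tuple $(f_1,\dots,f_s)$ defines a closed point of $\mathbb A^s_{k(B)}$ with residue field $F$. This point satisfies the equations of $Z_a$ and the equations
$$P_\omega(T)-\omega\,Q_\omega(T)=0\qquad(\omega\in B).$$
All these equations have degree at most $a$. Remove the other components of $Z_a$ and the zeros of the $Q_\omega$, $\omega\in B$. What remains of the zero set is the generic fiber of the generically finite map $V\dashrightarrow\mathbb A^r$ given by $B$. So our point is isolated, and Lemma 3.1 gives the spanning statement.

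Let $w_1,\dots,w_\Delta$ be monomials of degree at most $sa$ forming a basis of $F/k(B)$. Put $t=\lfloor a'/(2rs)\rfloor$. The $\Delta(t+1)^r$ polynomials
$$w_i\prod_{\omega\in B}P_\omega^{\,j_\omega}Q_\omega^{\,t-j_\omega}\qquad(0\le j_\omega\le t)$$
are $k$-linearly independent on $V$. They have degree at most $sa+rst\le a'$, so by $(*)$ they are independent on $Y^\circ$. Now (2) and (1) give
$$\Delta\le2sa'e\Bigl(\frac{2rs}{a'}\Bigr)^r\ll(\log n)^R\,n^{\varepsilon+(r-1)\theta}\,\frac{|G|}{n^r}.$$
Since $\varepsilon+(r-1)\theta\le(R-1)\theta$ and $\theta\ge\varepsilon$, this proves (5).

### Step 5. The case $r=1$

Here $V=Y^\circ$ and $F=k(Y)$. Step 4, Lemma 3.3 and (3) give
$$g(Y)-1\le s^2a\,\frac{\Lambda|G|}n\le\frac{s^2}\Lambda|G|.$$
Since $s^2/\Lambda\to0$, Lemma 2.2 forces $g(Y)\le1$, as required.

### Step 6. The case $r\ge2$ is impossible

**Reduction to a surface.** Choose an algebraically independent set $B_0\subset\Omega$ of size $r-2$. Let $F_0$ be the algebraic closure of $k(B_0)$ in $F$, and put $c=[F_0:k(B_0)]$. Let $J\le G$ be the pointwise stabilizer of $F_0$.

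The pointwise stabilizer of $B_0$ has index at most $n^{r-2}$ in $G$. It acts on $F_0$ through a group of order at most $c$. Therefore
$$|J|\ge|G|/(c\,n^{r-2}).$$

Let $\kappa$ be an algebraic closure of $F_0$, and put $E=(F\otimes_{F_0}\kappa)_{\rm red}$. This is a field, because $F_0$ is algebraically closed in $F$. It contains $F$ and has transcendence degree two over $\kappa$. The group $J$ acts faithfully on $E/\kappa$.

Let $u,v\in\Omega$ be algebraically independent over $\kappa$. Then $B_0\cup\{u,v\}$ is a transcendence basis of $F/k$. By Step 4, $E$ is spanned over $\kappa(u,v)$ by the monomials of degree at most $sa$ in the $f_i$, and
$$[E:\kappa(u,v)]\le[F:F_0(u,v)]\le\frac{\Lambda|G|}{c\,n^r}\le\frac{\Lambda|J|}{n^2}. \tag{6}$$
The stabilizer of $(u,v)$ in $J$ has order at most $[E:\kappa(u,v)]$. Hence
$$|J\cdot(u,v)|\ge n^2/\Lambda,\qquad|J\cdot u|\ge n/\Lambda. \tag{7}$$

**The fibrations have genus at most one.** Fix $u\in\Omega$ transcendental over $\kappa$. It can be completed to a pair $(u,v)$ as above. Let $E_u$ be the algebraic closure of $\kappa(u)$ in $E$. Put $c_u=[E_u:\kappa(u)]$, and let $g_u$ be the genus of the fibration $E_u$.

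As before, the pointwise stabilizer $J^u\le J$ of $E_u$ has order at least $|J|/(nc_u)$. Apply Lemma 3.3 to $E/\kappa(u)$. Each $f_i$ is either algebraic over $\kappa(u)$ or satisfies (6) in place of $v$. So
$$g_u-1\le\frac{s^2a\,\Lambda|J|}{c_u\,n^2}\le\frac{s^2}\Lambda\,|J^u|.$$
Lemma 2.2, applied to $J^u$ acting on $E/E_u$, gives $g_u\le1$.

**There are many conjugate fibrations.** Algebraic dependence over $k$ in $F$ defines a $G$-invariant loopless matroid of rank $r$ on $\Omega$. Each $J$-conjugate of $E_u$ meets $\Omega$ in a flat of rank $r-1$, and these flats cover $J\cdot u$. By Lemma 4.1 and (7), the number of conjugates is at least
$$\frac{n^{2^{2-r}}}{4\Lambda}.$$
By (3) and $r<R$, this tends to infinity with $n$.

**The contradiction.** Lemma 2.3 now gives a subgroup $J'\le J$ of bounded index whose commutator subgroup lies in a cyclic central subgroup. Since $E_u$ has unboundedly many $J$-conjugates, $J'$ does not preserve $E_u$. So some $v\in J'\cdot u$ lies outside $E_u$, and then $u,v$ are algebraically independent over $\kappa$.

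By (7) and Lemma 4.2,
$$n^2/\Lambda\ll|J'\cdot(u,v)|\le n^{3/2}.$$
This contradicts $\Lambda\le n^{1/16}$, which follows from (3) and $R\ge4$. Theorem A is proved. ∎

## 6. Proofs of the corollaries

We use the fact that $\operatorname{gon}(C)\ge\operatorname{gon}(C')$ whenever $C$ dominates $C'$ [Po, Proposition A.1].

**Proof of Corollary B.** Factor the cover into indecomposable covers $C_i\to C_{i-1}$, with degrees $n_i$ and monodromy groups $G_i$. Each $G_i$ is a section of $G$, and $G$ embeds in the iterated wreath product of the $G_i$. So $T$ is a section of some $G_i$.

By Babai–Cameron–Pálfy [BCP] and the classification of finite simple groups, a primitive group of degree $n$ with no section $\mathrm{Alt}_b$ has order at most $n^A$, where $A=A(b)$. Thus $|T|\le|G_i|\le n_i^A$.

If $|T|$ is large, then $n_i\ge n_0$, and $G_i$ has no abelian subgroup of bounded index. Lemma 2.1(3) then excludes case 2 of Theorem A. So
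$$\operatorname{gon}(C)\ge\operatorname{gon}(C_i)>|T|^{\varepsilon(A)/A}.$$
The constant $c$ absorbs the bounded values of $|T|$. The last assertion follows from Faltings–Frey. ∎

**Proof of Corollary C.** Take $\ell>p$, so that $G$ is $(p,m!)$-small. Choose a maximal subgroup $M$ of $HG^+$ containing $H$. Then $M$ does not contain $G^+$.

The cover $Y/M\to Y/HG^+$ is indecomposable, of degree $n$ say. In its monodromy group, the image of $G^+$ is nontrivial, perfect, and generated by elements of order $\ell$. Hence $n\ge\ell$, and the monodromy group has order at most $\ell^{m^2}\le n^{m^2}$.

This group has no normal abelian subgroup of index less than $\ell$, since such a subgroup would contain the image of $G^+$. For large $\ell$, Lemma 2.1(3) therefore excludes case 2 of Theorem A. Thus
$$\operatorname{gon}(Y/H)\ge\operatorname{gon}(Y/M)>\ell^{\varepsilon(m^2)}.\qquad∎$$

**Proof of Corollary D.** We use two results recorded in [CHT, Facts 3.1 and 3.4].

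* The $\mathbb Z_\ell$-cohomology is torsion-free for large $\ell$ (Gabber, Orgogozo). Hence $\dim H^i(\mathcal X_{\bar u},\mathbb F_\ell)$ is bounded.
* There is an open normal subgroup $\Pi\le\pi_1(U)$ whose image in $G_\ell$ is, for all large $\ell$, perfect and generated by its elements of order $\ell$ (Cadoret–Tamagawa).

Once $\ell>[\pi_1(U):\Pi]$, the image of $\Pi$ equals $G_\ell^+$. So $G_\ell^+$ is perfect and has bounded index. Apply Corollary C. ∎

**Proof of Corollary E.** Adjoin the $\ell$-th roots of unity to the ground field. This does not increase the degrees of points, and it can only shrink Galois images. The $\ell$-torsion now defines a geometrically connected Galois cover $Y\to U$ with group $G=\mathrm{Sp}_{2g}(\mathbb F_\ell)$. For $\ell\ge5$, the group $G=G^+$ is perfect.

A point whose Galois image is a proper subgroup $H<G$ lifts to a point of $Y/H$ with the same residue field. Apply Corollary C and Faltings–Frey to the finitely many curves $Y/H$. ∎

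## 7. Proof of Theorem F

The construction uses Lang's theorem in the manner familiar from the work of Abhyankar and Serre on projective polynomials. Put
$$u=\frac{(1-\alpha)(x-1)}{\lambda-1},\qquad v=\frac{\alpha x}\lambda .$$
The equation of the curve is $\Phi=0$, where
$$\Phi=u\,t^{q+1}+v(t-1)^{q+1}-uv=(u+v)t^{q+1}-vt^q-vt+v(1-u).$$
Equivalently, $t^q=M\cdot t$ for the Möbius transformation
$$M=\begin{pmatrix}v&-v(1-u)\\u+v&-v\end{pmatrix},\qquad\delta:=\det M=uv(1-u-v).$$

The linear polynomial $u+v$ equals $1$ at $x=\lambda$. Its slope is $(\lambda-\alpha)/(\lambda(\lambda-1))$, which is nonzero. So $\delta$ has simple zeros at $0,1,\lambda$ and no other zeros.

**Ramification.** Over a point of $U$, the fiber is the fixed scheme of $t\mapsto M^{-1}\cdot t^q$ on $\mathbb P^1$. This map has zero differential, so the fiber consists of $q+1$ reduced points. At the four other points, $\Phi$ becomes an Eisenstein polynomial, up to scaling:

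* At $x=0$, use the variable $t$. Here $v$ is a uniformizer, and $u$ and $1-u$ are units.
* At $x=1$, use $1-t$, which interchanges the roles of $u$ and $v$.
* At $x=\infty$, use $1/t$ and divide by $v(1-u)$.
* At $x=\lambda$, use $\tau=t-\alpha$. Since $\alpha^q=\alpha$, we have $\Phi=c_1\tau^{q+1}+c_2(\tau^q+\tau)+c_3$ with $c_1c_3-c_2^2=\delta$. At $x=\lambda$ this specializes to $\tau^{q+1}$. Since $\delta$ has a simple zero there, so does $c_3$.

Thus the cover is connected, and it is totally and tamely ramified at four points. At these points $t$ takes the values $0,1,\infty,\alpha$. Riemann–Hurwitz gives genus $q$.

Since $\Phi$ is quadratic in $x$ and $q\ge2$, the function $t$ has degree $2$. So the curve is hyperelliptic, and $k(t)$ is its unique rational subfield of index two.

Any isomorphism $C_{q,\alpha}\to C_{q,\beta}$ over the $x$-line therefore induces a Möbius transformation of $t$ fixing $0,1,\infty$. So it preserves $t$, and $\alpha=\beta$. Hence these covers have no nontrivial automorphisms and are pairwise nonisomorphic.

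**Monodromy.** By Lang's theorem, $M=g^{(q)}g^{-1}$ for some $g\in\mathrm{PGL}_2(k(x)^{\rm sep})$, where $g^{(q)}$ is obtained by raising the entries to the $q$-th power. The roots of $\Phi$ form the set $g\cdot\mathbb P^1(\mathbb F_q)$. A Galois automorphism $\sigma$ acts on them through $g^{-1}\sigma(g)\in\mathrm{PGL}_2(\mathbb F_q)$.

The monodromy group is generated by its inertia groups, which are cyclic of order $q+1$. By Dickson's list of subgroups, for large $q$ it is either cyclic or all of $\mathrm{PGL}_2(\mathbb F_q)$. The cover has no nontrivial automorphisms, so the group is not cyclic. We obtain at least $q-3$ pairwise nonconjugate surjections
$$\rho_{q,\alpha}:\pi_1^{\rm tame}(U)\to\mathrm{PGL}_2(\mathbb F_q).$$

**Expansion.** Let $\Gamma$ be the abstract group generated by $S$, and let $\Gamma_2$ be the subgroup generated by its squares. This is a normal subgroup of finite index, so it has a finite generating tuple $S_2$. Each $\rho_{q,\alpha}$ maps $\Gamma_2$ onto $\mathrm{PSL}_2(\mathbb F_q)$.

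The group $\mathrm{PSL}_2(\mathbb F_q)$ is transitive on $\mathbb P^1(\mathbb F_q)$, and the elements of $S_2$ are fixed words in $S$. So the spectral gap of our Schreier graph is at least a constant times that of the Cayley graph of $\mathrm{PSL}_2(\mathbb F_q)$ with respect to $\rho_{q,\alpha}(S_2)^{\pm1}$.

*(a)* Since $\mathrm{PSL}_2(\mathbb F_q)$ has trivial centralizer in $\mathrm{PGL}_2(\mathbb F_q)$, the map $\rho_{q,\alpha}$ is determined by its restriction to the normal subgroup $\Gamma_2$. The generating tuples $\rho_{q,\alpha}(S_2)$ therefore lie in at least $q-3$ different conjugacy classes.

Becker and Breuillard [BB, Theorem 1.2 and its extension to tuples] prove the following. For tuples of a fixed length, all but $O(q^{1/2})$ conjugacy classes of generating tuples of $\mathrm{PSL}_2(\mathbb F_q)$ give Cayley graphs with expansion at least a fixed positive constant. For large $q$, some $\alpha$ avoids the exceptional classes.

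*(b)* Every connected Cayley graph of $\mathrm{PSL}_2(\mathbb F_q)$ has diameter $(\log q)^{O(1)}$ [BGT, PS]. For generating sets of bounded size this gives a spectral gap $\gg(\log q)^{-O(1)}$, as in [EHK, §3]. So the family is esperantist for every $S$.

Finally, the groups $\mathrm{PSL}_2(\mathbb F_{q_0^j})$, for large $j$, are pairwise nonisomorphic and simple. Hence the closure of $\Gamma_2$ surjects onto their product. By [BGGT], these groups have generating pairs that expand uniformly. Choose two elements of $\pi_1^{\rm tame}(U)$ that map to such a pair in every factor, and add them and their inverses to $S$. The resulting Schreier graphs form an expander family. ∎
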